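\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\nL}{\mathfrak{n}}
\newcommand{\hL}{\mathfrak{h}}
\newcommand{\pL}{\mathfrak{p}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sol}{Sol}
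\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}

\title{\textbf{The Fundamental Principle for invariant systems of differential equations on symmetric spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the integral representation theorem of Ehrenpreis and Palamodov to all invariant systems of differential equations on homogeneous vector bundles over symmetric spaces of non-compact type $G/K$. Every smooth solution is a superposition of the $K$-translates of finitely many algebraic families of exponential solutions, with hyperfunction boundary data. The solutions of moderate growth are exactly the superpositions with tempered data. As a consequence, the Casselman--Wallach globalization and Casselman's comparison theorem extend to all finitely generated $(\g,K)$-modules, admissible or not.
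\end{abstract}

\tableofcontents

\section{Introduction}

On $\R^m$, the solutions of a system $Du=0$ with constant coefficients are described by the Fundamental Principle of Ehrenpreis \cite{Eh} and Palamodov \cite{Pa}. There are finitely many algebraic varieties $Y_j\subset\C^m$ and vector valued polynomials $p_j$ such that $p_j(\lambda,x)e^{\langle\lambda,x\rangle}$ is a solution for $\lambda\in Y_j$, and every smooth solution has the form
\begin{equation}\label{eq:euclid}
u(x)=\sum_j\int_{Y_j}p_j(\lambda,x)\,e^{\langle\lambda,x\rangle}\,d\mu_j(\lambda).
\end{equation}
This goes well beyond the accompanying criterion for the solvability of $Df=g$. The criterion is a division theorem for entire functions, whereas \eqref{eq:euclid} requires their extension, with bounds, from varieties with multiplicities.

On a symmetric space of non-compact type $X=G/K$, the model for \eqref{eq:euclid} is the Helgason conjecture, proved in \cite{K6}: joint eigenfunctions of the invariant differential operators are Poisson integrals of hyperfunctions. The theories of Kashiwara--Schmid \cite{KS} and Casselman--Wallach \cite{Ca,Wa} extend this to the systems attached to Harish-Chandra modules. In all these cases the varieties $Y_j$ are points. Varieties of positive dimension were considered by Oshima, Saburi and Wakayama \cite{OSW} for trivial bundles. Olbrich and Palmirotta \cite{OP} began the study of arbitrary invariant systems on homogeneous vector bundles. They conjectured the solvability criterion and proved it on the hyperbolic plane.

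Does the whole Fundamental Principle hold in their setting? We show that it does, for every symmetric space of non-compact type, every bundle and every invariant system. Each smooth solution can be written as
\begin{equation}\label{eq:FP}
u=\sum_j\int_{Y_j\times K}k\cdot e_j(\lambda)\,d\mu_j(\lambda,k),
\end{equation}
where the $e_j(\lambda)$ are solutions which are exponential polynomials in horospherical coordinates. The precise statement is Thm.~\ref{thm:FP} in Section~\ref{sect:stat}, which closes with a review of the known cases. The solvability criterion is needed along the way and is proved by the same induction.

Section~\ref{sect:strategy} sets up the strategy. A system is encoded by a finitely generated $(\g,K)$-module $V$. For $z$ in a suitable ideal of the center of $\U(\g)$, of finite codimension when $G$ is semi-simple, we factor the action of $z$ on solutions as
\[
\Sol(V)\xrightarrow{\ \text{boundary data}\ }
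\bigoplus_{Q=LN_Q}\big\{\text{families in }\Sol(V/\nL_QV)\big\}
\xrightarrow{\ \text{Poisson integrals}\ }\Sol(V).
\]
Here $Q$ runs through the maximal standard parabolic subgroups, so the systems in the middle belong to groups of smaller semi-simple rank.

The factorization is constructed in Section~\ref{sect:inv}. The obstacle, already met in \cite{OP}, is that the number of intertwining conditions in the Paley--Wiener theorem grows with the $K$-type. We remove these conditions by an entire partition of unity which depends on the $K$-type. It is exponentially large in some region. Since we pass to \emph{maximal} parabolic subgroups only, this happens only where the spectral parameter is small compared with the $K$-type, and there Fourier transforms are exponentially small. The idea of averaging $K$-type dependent multipliers over the Weyl group is due to Gimperlein, Kr\"otz, Kuit and Schlichtkrull \cite{GKKS}, who used it for a single spherical principal series.

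Section~\ref{sect:ind} carries out the induction. In Section~\ref{sect:beyond} we deduce the Casselman--Wallach theory for non-admissible modules.

\section{The Fundamental Principle}\label{sect:stat}

\subsection{Invariant systems and their exponential solutions}

The proof passes through Levi subgroups, so we let $G$ be any real reductive group of Harish-Chandra class. This includes all connected semi-simple groups with finite center. Let $K$ be maximal compact, $\g=\kk\oplus\pL$, and let $MAN$ be a minimal parabolic subgroup. Write $G={}^0G\times A_G$, where $A_G$ is the split center, and put $l=\dim\aL-\dim\aL_G$. An invariant form on $\g$ fixes a metric on $X=G/K$ and a Casimir element $\Omega$. The closed ball of radius $r$ about the origin is $B_r$.

A finite-dimensional unitary representation $(\tau,E_\tau)$ of $K$, with dual $\tilde\tau$, defines a homogeneous bundle $\E_\tau$. Let $C_r^\infty(X,\E_\tau)$ be the space of smooth sections supported in $B_r$, and put $\|f\|_m=\sum_{j\le m}\|\Omega^jf\|_{L^2}$. A distribution section $u$ of $\E_{\tilde\tau}$ has \emph{moderate growth} if, for some $m$,
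\[
\|u\|_{(m)}=\sup\{e^{-mr}|\langle u,f\rangle| \;:\; r\ge0,\ f\in C_r^\infty(X,\E_\tau),\ \|f\|_m\le1\}<\infty .
\]
These sections form the dual $\cS'$ of Casselman's Schwartz space $\cS$, whose elements decrease faster than any exponential together with their derivatives. Throughout, $\CC$ denotes one of the two classes $C^\infty$ and $\cS'$.

The distribution sections of $\E_\tau$ supported at the origin form the projective $(\g,K)$-module
$P_\tau=\U(\g)\otimes_{\U(\kk)}E_\tau$.
Transposition identifies the invariant differential operators $D$ from $\E_{\tilde\tau}$ to $\E_{\tilde\gamma}$ with the homomorphisms $D^t:P_\gamma\to P_\tau$, see \cite[Sect.~2]{OP}. Every finitely generated $(\g,K)$-module $V$ is the cokernel of some $D^t$, and
\[
\Sol(V):=\Hom_{(\g,K)}(V,\CC(G))=\{u\in\CC(X,\E_{\tilde\tau}) : Du=0\}.
\]
The group $G$ acts on this space by left translations. We abbreviate $\Ext^p_{(\g,K)}(V,\CC(G))$ to $\Ext^p(V)$. This is the cohomology of $\Sol(P_\bullet)$ for any resolution $P_\bullet$ of $V$ by modules $P_\tau$, and it vanishes for $p>\dim X$.

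\begin{defn}
A solution $e$ is called exponential, of order $\le d$ and exponent $\lambda\in\aL_\C^*$, if the left action of $\nL^d$ and of $(H+\lambda(H))^d$, $H\in\aL$, annihilates it. Then
\[
e(\exp(H)nk)=e^{\lambda(H)}\tilde\tau(k)^{-1}p(H,n)
\]
with a polynomial $p$ on $\aL\times N$. A family of such solutions $e(\lambda)$, with $\lambda$ in an algebraic variety $Y\subset\aL^*_\C$, is called algebraic if $p$ is also a polynomial in $\lambda$.
\end{defn}

For $\delta\in\widehat K$, let $|\delta|$ be $2$ plus the length of a highest weight. Fix an orthonormal basis $(\phi_i)$ of $L^2(K)$ consisting of matrix coefficients. If $\phi_i$ belongs to $\delta$, we write $i\in\delta$ and $|i|=|\delta|$. We put $\varphi*u=\int_K\varphi(k)\,k\cdot u\,dk$, and we let $\Delta_K$ be $1$ plus the non-negative Casimir element of $K$.

\subsection{Statement of the results}

\begin{thm}[Fundamental Principle]\label{thm:FP}
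Let $D$ be an invariant differential operator between homogeneous vector bundles over $X$. There are finitely many algebraic families $e_j(\lambda)$, $\lambda\in Y_j$, of exponential solutions of $Du=0$, and an integer $d$, with the following properties.
\begin{itemize}
\item[(a)] Every smooth solution has the form \eqref{eq:FP}, where $\mu_j=\sum_i\mu_{ji}\otimes\phi_i$ is a hyperfunction on $K$ with values in the rapidly decreasing measures on $Y_j$. This means that
\[
u=\sum_{\delta\in\widehat K}\Big(\sum_{i\in\delta}\sum_j\int_{Y_j}\phi_i*e_j(\lambda)\,d\mu_{ji}(\lambda)\Big)\quad\text{in }C^\infty,
\]
and that $\sum_ie^{-\epsilon|i|}\int(1+|\lambda|)^re^{r|\re\lambda|}\,d|\mu_{ji}|<\infty$ for all $r,\epsilon>0$.
\item[(b)] Every smooth solution is also the sum of a series $\sum_\nu\varphi_\nu*e_\nu$. Here $e_\nu$ is an exponential solution of order $\le d$, and $\varphi_\nu\in L^2(K)$ is a unit vector in the span of the matrix coefficients of some $\delta_\nu\in\widehat K$. For every continuous semi-norm $p$ on $C^\infty$ and every $\epsilon>0$,
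\begin{equation}\label{eq:abs}
\sum_\nu\big(p(\varphi_\nu*e_\nu)+e^{-\epsilon|\delta_\nu|}p(e_\nu)\big)<\infty .
\end{equation}
\item[(c)] The solutions of moderate growth are exactly the distributions
\[
u=\sum_j\Delta_K^m\int_{Y_j\times K}k\cdot e_j(\lambda)\,d\mu_j(\lambda,k),
\]
where $m\in\mathbb N$ and the $\mu_j$ are Radon measures supported in $|\re\lambda|\le m$ with $\int(1+|\lambda|)^{-m}d|\mu_j|<\infty$.
\end{itemize}
\end{thm}

The Cauchy--Riemann equation on the upper half plane shows that the features which are absent from \eqref{eq:euclid} are unavoidable. Its $N$-invariant solutions are constant, so one needs the solution $z$, which is a non-constant polynomial on $N$. Then \eqref{eq:FP} is Schwarz's formula, and a general holomorphic function requires a hyperfunction.

The following statement is proved together with Thm.~\ref{thm:FP}. For $\CC=C^\infty$ it is the solvability criterion of \cite[Conj.~1]{OP}.

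\begin{thm}\label{thm:ext}
For both classes $\CC$, and every finitely generated $(\g,K)$-module $V$, we have $\Ext^p(V)=0$ for $p\ge1$.
\end{thm}

In particular $D$ has closed range in $C^\infty$, so the range of $D^t$ is the annihilator of the solutions. Thm.~\ref{thm:FP} then yields a Nullstellensatz.

\begin{cor}
A compactly supported distribution section equals $D^tf$ for some compactly supported $f$ if and only if it annihilates $k\cdot e_j(\lambda)$ for all $j$, $\lambda\in Y_j$ and $k\in K$.
\end{cor}

Representations of this kind were previously available in the following situations.
\begin{itemize}
\item For $G=\R^m$ they are due to Ehrenpreis and Palamodov. This case starts our induction.
\item For joint eigenfunctions on $X$, (a) corresponds to the Helgason conjecture \cite{K6}, and (c) to a theorem of Oshima and Sekiguchi \cite{OS}.
\item If $V$ is a Harish-Chandra module, (a) and (b) follow from the description of the maximal globalization \cite{KS,GKKS}, and (c) from the Casselman--Wallach theorem. The smooth case of Thm.~\ref{thm:ext} is then the vanishing theorem of \cite{KS,Ka}. Of these results we use only the Casselman--Wallach theorem.
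\item For trivial $K$-representations, a Fundamental Principle was announced in \cite{OSW}.
\end{itemize}
Our results concern solutions on all of $X$. Proper convex subsets are not treated.

\section{On the Fourier transform and general strategy}\label{sect:strategy}

The letter $C$ denotes varying positive constants. They may depend on $G$, $\tau$ and fixed algebraic data, but never on the $K$-type $\delta$, the radius $r$, or the parameters $n,s$ below.

\subsection{Radon transforms and Paley--Wiener theory}

Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak m$ and $\hL=\ii\mathfrak t\oplus\aL=\hL'\oplus\aL_G$. Real and imaginary parts of $\Lambda\in\hL_\C^*$ refer to $\hL^*$, and $\Lambda'=\Lambda|_{\hL'}$. Let $W_G$ be the complex Weyl group. We identify the center $Z_G$ of $\U(\g)$ with $\C[\hL_\C^*]^{W_G}$, and we add a constant to $\Omega$ so that $\Omega(\Lambda)=\langle\Lambda,\Lambda\rangle$. We write $Z'$ and $\Omega'$ for the corresponding objects of ${}^0G$, and $\OO_G$ for the $W_G$-invariant entire functions. The normalized principal series $I(\sigma,\lambda)$, $\sigma\in\widehat M$, has infinitesimal character $\Lambda_\sigma+\lambda$ with $\Lambda_\sigma$ real.

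Let $Q=LN_Q$ be a standard parabolic subgroup, $K_L=K\cap L$ and $X_L=L/K_L$. Let $\Delta_Q$ be the set of roots of $\hL$ in $\nL_{Q,\C}$. The functor $r_QV=(V/\nL_QV)\otimes e^{-\rho_Q}$ is left adjoint to normalized induction $i_Q$, which on $K$-modules is $\Ind_{K_L}^K$. Both functors are compatible with $Z_G\subset Z_L$. We have $r_QP_\tau=P^L_\tau$, the corresponding module for $L$, and we put
\[
\II=i_QP_\tau^L .
\]
A section $v$ on $X_L$, multiplied by $e^{\rho_Q}$, extends to an $N_Q$-invariant section $v^\sharp$ on $X$. This defines continuous maps $\Sol(r_QV)\to\Sol(V)$, which preserve exponential solutions and their orders. The Radon transform is given by $\langle v,R_Qf(k)\rangle=\langle k\cdot v^\sharp,f\rangle$. It maps the isotypic component $C_r^\infty(X,\E_\tau)_\delta$ into
\[
\mathcal C^Q_{r,\delta}=\big(\Ind_{K_L}^KC_r^\infty(X_L,\E_\tau)\big)_\delta ,
\]
and on $P_\tau$ it is the adjunction map $P_\tau\to\II$.

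As in \cite{OP2}, the Fourier transform of a compactly supported section is
\[
\hat f(\lambda,k)=\int_G\tau(\kappa(g^{-1}k))^{-1}a(g^{-1}k)^{-\lambda-\rho}f(g)\,dg,\qquad g\in\kappa(g)a(g)N .
\]
We view $\hat f(\lambda)$ as an element of $\Ind_M^KE_\tau$, with the $L^2$-norm. Its component with values in the $\sigma$-isotypic part of $E_\tau$ is $\hat f(\sigma,\lambda)$. For $\Phi\in\mathcal C^Q_{r,\delta}$ or $\Phi\in\II$ we put $\hat\Phi(\lambda,k)=\widehat{\Phi(k)}(\lambda,1)$, so that $\widehat{R_Qf}=\hat f$. In this way $P_\tau\subset\II$ become spaces of polynomial maps on $\aL_\C^*$. The action of $Z_L$ extends to $\OO_L$: a function $a$ multiplies the $\sigma$-component by $a(\Lambda_\sigma+\lambda)$. The algebra $\End(P_\tau)$ acts on all these spaces by the same $\End_M(E_\tau)$-valued polynomials, hence commutes with $\OO_L$.

An entire function is of \emph{class $PW_r$} if it is $O((1+|\lambda|)^{-m}e^{r|\re\lambda|})$ for every $m$. We use the Casselman--Wallach theorem in the form of \cite[Thm.~1.1]{BK}: any two $G$-continuous norms on a Harish-Chandra module $V$ agree on $V_\delta$ up to a factor $|\delta|^C$.

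\begin{lem}\label{lem:PW}
\begin{itemize}
\item[(a)] If $\Phi\in\mathcal C^Q_{r,\delta}$, then $\hat\Phi$ is of class $PW_r$ and lies in $\OO_L\II_\delta$. Every element of $\OO_GP_{\tau,\delta}$ of class $PW_r$ is the Fourier transform of a unique $f\in C_r^\infty(X,\E_\tau)_\delta$.
\item[(b)] If $f\in C_r^\infty(X,\E_\tau)$ and $\lambda\in\ii\aL^*$, then $(1+|\lambda|)^m\|\hat f(\lambda)\|\le C_me^{Cr}\|f\|_m$. If $f$ has type $\delta$, then also, with some $c_r>0$,
\[
(1+|\lambda|)^m\|\hat f(\lambda)\|\le C_{m,r}\,e^{|\lambda'|/c_r-c_r|\delta|}\|f\|_m .
\]
\item[(c)] If $f\in C_r^\infty(X,\E_\tau)_\delta$, then $\|f\|_0\le|\delta|^Ce^{Cr}\sup_{\lambda\in\ii\aL^*}(1+|\lambda|)^C\|\hat f(\lambda)\|$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The growth estimate is standard. A linear relation between finitely many derivatives of $\hat\Phi$ at finitely many points is the pairing of $\Phi$ with a real analytic section of type $\tilde\delta$ on $K\times_{K_L}X_L$. If the relation holds on $\II_\delta$, this section vanishes to infinite order along $K/K_L$, hence identically. So, on any finite set, $\hat\Phi$ agrees to any given order with an element of $\II_\delta$.

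The polynomial maps $\aL_\C^*\to(\Ind_M^KE_\tau)_\delta$ form a finitely generated $Z_L$-module, and $\hat\Phi$ is a global section of the associated coherent analytic sheaf on the affine space $\hL_\C^*/W_L$. By Krull's intersection theorem it is a section of the subsheaf generated by $\II_\delta$. Cartan's Theorem B gives $\hat\Phi\in\OO_L\II_\delta$.

By Arthur's Paley--Wiener theorem \cite{Ar,De,BS}, a function of class $PW_r$ comes from $C_r^\infty(X,\E_\tau)_\delta$ if it satisfies all relations of the above kind which hold for all Fourier transforms. The elements of $\OO_GP_{\tau,\delta}$ do, since they are locally uniform limits of elements of $P_{\tau,\delta}$.

(b) Applying powers of $\Omega$, we may assume $m=0$. The first bound is then obvious. For $gK\in B_r$, the Fourier kernel extends holomorphically in $k$ to a fixed neighbourhood of $K$ in $K_\C$. There it is $O(e^{C_r|\lambda'|})$, because the $A_G$-part of $a(g^{-1}k)$ does not depend on $k$. This gives the second bound.

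(c) We use Harish-Chandra's Plancherel theorem \cite{HC}. For fixed $\tau$ it involves finitely many series $\pi_\nu$, each induced from a discrete series representation, and the densities have polynomial growth. Write the discrete series representation as a quotient of a principal series. Induction gives surjections $I(\sigma,\lambda_0+\nu)\to\pi_\nu$ which do not depend on $\nu$ in the compact picture. By the Casselman--Wallach theorem their norm on the type $\delta$ is at most $|\delta|^C$. Lifting the $K$-maps $E_\tau\to\pi_\nu$, we get $\|\pi_\nu(f)\|\le|\delta|^C\|\hat f(\lambda_0+\nu)\|$. Finally, for every polynomial $p$, the Phragm\'en--Lindel\"of principle gives $\|p\hat f(\lambda)\|\le e^{r|\re\lambda|}\sup_{\ii\aL^*}\|p\hat f\|$.
\end{proof}

\subsection{Expansions of solutions and reduction of the rank}

\begin{defn}
A $d$-expansion of $u\in\Sol(V)$ is a representation $u=\sum_\nu\varphi_\nu*e_\nu$, with $\varphi_\nu$ as in Thm.~\ref{thm:FP}(b) and $e_\nu\in\Sol(V)$, subject to the following conditions.
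\begin{itemize}
\item If $\CC=C^\infty$, the $e_\nu$ are exponential of order $\le d$, and \eqref{eq:abs} holds.
\item If $\CC=\cS'$, then $\nL^de_\nu=0$, and $\sum_\nu|\delta_\nu|^{-m}\|e_\nu\|_{(m)}<\infty$ for some $m$.
\end{itemize}
The solutions which have a $d$-expansion form the subspace $\Sol^d(V)$.
\end{defn}

In the second case the series converges in $\cS'$, as one sees by pulling out a power of $\Delta_K$. Index the terms by all possible $\varphi$ and, if $\CC=C^\infty$, all exponents. Then the $d$-expansions form a Fr\'echet space, respectively a countable union of Banach spaces, and summation is continuous. Clearly $\Sol^d$ is a subfunctor of $\Sol$.

A family $(x_i)$ in a Fr\'echet space is called \emph{tame} if it is rapidly decreasing in $|i|$. A family in a countable union of Banach spaces is called \emph{tame} if it is polynomially bounded in one of them. Tame families lift along continuous surjections. In the first case this holds because completed projective tensor products preserve surjections of Fr\'echet spaces; for the same reason families of growth $e^{o(|i|)}$ lift. In the second case it follows from Grothendieck's factorization theorem.

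We shall prove by induction on $l$ that every finitely generated $V$ satisfies
\[
\textbf{(A)}\quad\Ext^p(V)=0\ \text{ for }p\ge1,\qquad\qquad
\textbf{(B)}\quad\Sol(V)=\Sol^d(V)\ \text{ for some }d.
\]
The starting point is the Euclidean theory.

\begin{thm}[Ehrenpreis, Malgrange, Palamodov]\label{thm:EP}
Let $G=\R^m$ and let $V$ be finitely generated. Then \textbf{(A)} holds. There are finitely many algebraic families of exponential solutions such that $\Sol(V)$ consists of the integrals \eqref{eq:euclid}. For $\CC=C^\infty$, the measures integrate $(1+|\lambda|)^re^{r|\re\lambda|}$ for all $r$. For $\CC=\cS'$, they are supported in $|\re\lambda|\le r$ and integrate $(1+|\lambda|)^{-r}$, for some $r$.
\end{thm}

For $C^\infty$ see \cite{Eh,Pa} and \cite[Chap.~VII]{Ho}. The Fourier transforms of $\cS$ are the entire functions which decrease rapidly in every tube $|\re\lambda|<r$. So the case $\cS'$ is the dual form of the division and extension theorems with polynomial bounds in such tubes, for which see \cite[Chap.~IV]{dR}.

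If $l=0$, then $G=K\times A$, and \textbf{(A)} and \textbf{(B)} follow from Thm.~\ref{thm:EP}. Only the passage from integrals to series for $C^\infty$ needs a word. Let $p$ be a continuous semi-norm. By the open mapping theorem, the integrals with $\sum_j\int p(e_j(\lambda))\,d|\mu_j|\le1$ fill a neighbourhood of $0$ in $\Sol(V)$. They are limits of finite sums $\sum e_\nu$ of multiples of the $e_j(\lambda)$ with $\sum p(e_\nu)\le1$. Thus summation is an almost open map of Fr\'echet spaces, hence onto.

The inductive step rests on the following factorization. For a function $g$ of one variable put
\[
g^Q(\Lambda)=\prod_{\beta\in\Delta_Q}g(\langle\Lambda,\beta\rangle).
\]
This function is $W_L$-invariant. If $q$ is a monic polynomial with real zeros, we call $q^Q\in Z_L$ a \emph{root polynomial}. Endomorphisms of a module, in particular central elements, act on its solutions by composition.

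\begin{prop}\label{prop:key}
Let $l\ge1$. For every $\tau$, and every monic $q$ with real zeros, there is an ideal $\fI=\fI(\tau,q)\subset Z'$ of finite codimension with the following property. Given $z\in\fI$ and $u\in\Sol(P_\tau)$, there are linear maps
\[
b_{Q,\iota,i}:\Sol(P_\tau)\to\Sol(r_QP_\tau),\qquad h_{\iota,i}:\Sol(P_\tau)\to\Sol(P_\tau),
\]
where $Q$ runs through the maximal standard parabolic subgroups and $\iota\in\{0,1\}$, such that:
\begin{itemize}
\item[(i)] All these maps commute with $\End(P_\tau)$, and the $h_{\iota,i}$ commute with $G$.
\item[(ii)] If $\CC=\cS'$, then $h_{\iota,i}$ is the identity. If $\CC=C^\infty$, then for every continuous semi-norm $p$ there is another one, $p'$, such that for all $v$, $i$ and $\epsilon>0$
\[
p(h_{\iota,i}(\phi_i*v))\le|i|^Cp'(v),\qquad p(h_{\iota,i}v)\le C_\epsilon e^{\epsilon|i|}p'(v).
\]
\item[(iii)] The families $(b_{Q,\iota,i}u)_i$ are tame, and
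\[
zu=\sum_{Q,\iota,i}h_{\iota,i}\big(\phi_i*(q^Qb_{Q,\iota,i}u)^\sharp\big).
\]
\end{itemize}
\end{prop}

By (ii), the series $\sum_ih_{\iota,i}(\phi_i*v_i)$ converges for every tame family $(v_i)$.

\section{On the inversion of the Radon transforms}\label{sect:inv}

In this section we prove Prop.~\ref{prop:key}. Let $W^{\aL}\subset W_G$ be the normalizer of $\aL$; its elements have representatives in $K$. We call $\Lambda$ \emph{$Q$-generic} if $\langle\im\Lambda,\beta\rangle\ne0$ for all $\beta\in\Delta_Q$. Three elementary facts will be used.
\begin{itemize}
\item[(G1)] If $\Lambda$ is $Q$-generic, the stabilizer of $\im\Lambda$ in $W_G$ lies in $W_L$, since it is generated by reflections.
\item[(G2)] Elements of $\aL^*$ which are conjugate under $W_G$ are conjugate under $W^{\aL}$. To see this, make both dominant.
\item[(G3)] An algebraic set without $Q$-generic points lies in the zero set of a root polynomial. Indeed, on each irreducible component some $\langle\cdot,\beta\rangle$ is real on an open subset, hence a real constant.
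\end{itemize}

\subsection{Denominators for the intertwining conditions}

The following lemma replaces an explicit knowledge of the intertwining conditions. It combines shifts by finite-dimensional representations, as in \cite{VW}, with the separation of infinitesimal characters by their imaginary parts, compare \cite{SV}.

\begin{lem}\label{lem:denom}
There are a locally finite set $\Sigma\subset\R$, bounded above, and monic polynomials $q_n$, $n\ge2$, with zeros in $\Sigma$, such that:
\begin{itemize}
\item[(a)] $\deg q_n\le Cn$, and $q_n$ has at most $C$ zeros in any unit interval, counted with multiplicity;
\item[(b)] $q_{|\delta|}^Q\,\II_\delta\subset Z_LP_{\tau,\delta}$ for all $\delta$ and all proper standard parabolic subgroups $Q$.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to treat one $Q$. Let $v_0\in\bigwedge\g$ span the top exterior power of $\nL_Q$. Then $Q$ acts on $v_0\otimes v_0$ by $e^\varpi$, where $\varpi=4\rho_Q$. Let $F$ be the dual of the irreducible $G$-module generated by this vector. For $\xi\in F$ put $\alpha_\xi(k)=\langle\xi,k(v_0\otimes v_0)\rangle$; then $\nL_QF=\{\xi:\alpha_\xi(1)=0\}$. The space $\cA_1$ of these functions contains $1$, is stable under complex conjugation, and separates the points of $K/K_L$. Hence its powers $\cA_m$ exhaust the $K$-finite functions on $K/K_L$.

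In the compact picture, all modules $i_Q(P_\tau^L\otimes e^{m\varpi})$ have the underlying space $\II$. Let $\pi_m$ denote their actions; they commute with $Z_L$. Let $E$ be the generating copy of $E_\tau$ in $P_\tau\subset\II$, and put $J_m=Z_L\pi_m(\U(\g))E$. Thus $J_0=Z_LP_\tau$. The multiplication $\xi\otimes\psi\mapsto\alpha_\xi\psi$ intertwines $F\otimes\pi_{m+1}$ with $\pi_m$. Therefore $\cA_1J_1$ is a finitely generated $\pi_0$-module containing $J_0$.

\emph{Step 1: a root polynomial $q_0^Q$ annihilates $\cA_1J_1/J_0$.}
Otherwise, by (G3), the annihilator of this module in $Z_L$ has a $Q$-generic zero $\Lambda$. Since $Z_L$ acts on $\II$ through its values on the spaces $\Lambda_\sigma+\aL^*_\C$, we may assume $\im\Lambda\in\aL^*$. By Nakayama's lemma, applied to finitely many generating isotypic components, $\cA_1J_1/J_0$ has an irreducible quotient $\pi$ on which $Z_L$ acts by evaluation at $\Lambda$.

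Embed $\pi$ into some $I(\sigma_1,\lambda_1)$. If $\alpha$ is a simple restricted root with $\langle\lambda_1,\alpha\rangle\notin\R$, then $I(\sigma_1,\lambda_1)\cong I(s_\alpha\sigma_1,s_\alpha\lambda_1)$, because the rank one intertwining operators are regular and invertible off the real axis \cite{KnSt}. By (G2) we can thus arrange $\im\lambda_1=\im\Lambda$, and then $\Lambda_{\sigma_1}+\lambda_1\in W_L\Lambda$ by (G1). Induction in stages gives $\pi\subset i_QV_1$, where $V_1$ has infinitesimal character $\Lambda$ as a module for $L$.

Let $V_2$ be the quotient of $J_1$ by the maximal ideal of $\Lambda$ in $Z_L$. It is generated by $E$ and has infinitesimal character $\Lambda+\varpi$. The surjection $F\otimes V_2\to\pi$ yields a non-zero map
\[
\Psi:r_Q(F\otimes V_2)\to V_1 .
\]
Filter $\nL_QF$ so that $\nL_Q$ acts trivially on the quotients. By Kostant's theorem \cite{Ko}, the generalized infinitesimal characters of $r_Q(\nL_QF\otimes V_2)$ have the form $w(\Lambda+\varpi)+\nu$, where $w\in W_G$ and $\nu$ is a weight of $\nL_QF$. This set is $W_L$-stable. If it contained $\Lambda$, then $w\in W_L$ by (G1), and so $\nu+\varpi$ would vanish on the split center of $L$. This is false for the weights of $\nL_QF$.

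Hence $\Psi(\xi\otimes v)=\alpha_\xi(1)\Psi_0(v)$ with a linear map $\Psi_0$ whose kernel is $\mathfrak q$-stable. Choose $\xi$ with $\alpha_\xi=1$. Since $E\subset J_0$ maps to zero in $\pi$, we get $\Psi_0(E)=0$. But $V_2=\U(\mathfrak q)E$, so $\Psi=0$, a contradiction.

\emph{Step 2: iteration.}
The isomorphism $P^L_\tau\cong P_\tau^L\otimes e^{m\varpi}$ which fixes $E_\tau$ turns Step~1 into $q_0^Q(\cdot+m\varpi)\cA_1J_{m+1}\subset J_m$. Hence
\begin{equation}\label{eq:iter}
\prod_{0\le j<m}q_0^Q(\cdot+j\varpi)\;\cA_mJ_m\subset J_0 .
\end{equation}

\emph{Step 3: $\II_\delta\subset\cA_mJ_m$ for $m\ge C|\delta|$.}
We first note that every finite-dimensional $K$-module $E_1$ satisfies
\begin{equation}\label{eq:cov}
S(E_1)_\delta\subset S(E_1)^K\cdot S^{\le C|\delta|}(E_1).
\end{equation}
Indeed, by highest weight theory there is a finite-dimensional $E_2$ such that each $\tilde\delta$ occurs in some $S^j(E_2)$ with $j\le C|\delta|$. The algebra $(S(E_1)\otimes S(E_2))^K$ has finitely many bihomogeneous generators. A monomial in them of degree $j$ in $E_2$ has at most $j$ factors outside $S(E_1)^K$. Contraction with $S^j(E_2)^*$ gives \eqref{eq:cov}.

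Now filter $\II$ by the order filtration of $P_\tau^L$. Then $\gr\II=\cB\otimes E$, where $\cB=\Ind_{K_L}^KS(\pL_L)$ and $\pL_L=\pL\cap\mathfrak l=\g/(\kk+\nL_Q)$. For $Y\in\g$ and any $m$, the symbol of $\pi_m(Y)$ is the element $k\mapsto\mathrm{Ad}(k^{-1})Y \bmod(\kk+\nL_Q)$ of $\cB$. These symbols and $\cA_1$ generate $\cB$, since $\cB$ is a quotient of $\Ind_{K_L}^KS(\g)=(\bigcup_m\cA_m)\otimes S(\g)$. Moreover, $\cB^K=S(\pL_L)^{K_L}$ is finite over $\gr Z_L$. So \eqref{eq:cov}, for $E_1=\cA_1\oplus\g_\C$, gives
\[
(\gr\II)_\delta\subset\gr Z_L\cdot\cA_m\cdot S(\g)\cdot E\subset\gr(\cA_mJ_m)\qquad\text{for }m\ge C|\delta| .
\]
Step 3 follows by induction on the order.

By \eqref{eq:iter} we can take $q_n(t)=\prod_c\prod_{0\le j<Cn}q_0(t+jc)$, where $c$ runs through the positive numbers $\langle\varpi,\beta\rangle$, $\beta\in\Delta_Q$.
\end{proof}

\subsection{A trace operator}

Let $\YY$ be the union of the affine spaces $w(\Lambda_\sigma+\aL_\C^*)$, where $w\in W^{\aL}$ and $\sigma$ occurs in $\tau$. Suppose that $\Lambda\in\YY\cap w\YY$ is $Q$-generic. The elements of $\YY$ have imaginary parts in $\aL^*$, so (G2) and (G1) give $w\in W_LW^{\aL}$. Thus the $W_L$-stable algebraic sets $W_L\YY$ and $\bigcup_{w\notin W_LW^{\aL}}w\YY$ have no $Q$-generic point in common. By (G3) and the Nullstellensatz, there is $c_Q\in Z_L$ which vanishes on the second set and agrees with a root polynomial on the first. We choose it to depend on $\Lambda'$ only. Put $\tr a=\sum_{w\in W_G}a\circ w$.

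\begin{lem}\label{lem:trace}
The formula $\Theta_Q(a\hat f)=\tr(c_Qa)\hat f$, for $a\in\OO_L$ and $f\in P_{\tau,\delta}$, defines a linear map $\Theta_Q:\OO_LP_{\tau,\delta}\to\OO_GP_{\tau,\delta}$. It commutes with $\End(P_\tau)$, preserves each class $PW_r$, and satisfies
\[
\|\Theta_Q\psi(\lambda)\|\le C(1+|\lambda|)^C\max_{w\in W^{\aL}}\|\psi(w\lambda)\|,\qquad\lambda\in\ii\aL^* .
\]
\end{lem}

\begin{proof}
For $f\in P_\tau$ we have $\|\hat f(\sigma,\lambda)\|^2=\dim\sigma\cdot\sum_t\|t(f)\|^2$. Here $t$ runs through an orthonormal basis of $\Hom_K(E_\tau,I(\sigma,\lambda))=\Hom_{(\g,K)}(P_\tau,I(\sigma,\lambda))$. For imaginary $\lambda$ and $w_1\in W^{\aL}$, the representations $I(\sigma,\lambda)$ and $I(w_1\sigma,w_1\lambda)$ are unitarily equivalent. Therefore $\hat f(w_1\sigma,w_1\lambda)\mapsto\hat f(\sigma,\lambda)$, $f\in P_{\tau,\delta}$, is a well-defined isometry. In particular it respects linear relations with coefficients rational in $\lambda$. So it is given, for generic $\lambda$, by a rational matrix $A_{w_1}(\sigma,\lambda)$.

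At $\Lambda=\Lambda_\sigma+\lambda$, only the elements $w\in W_LW^{\aL}$ contribute to $\tr(c_Qa)$. For each of them choose $w_1\in W^{\aL}$ with $w\in W_Lw_1$. Then $a(w\Lambda)=a(\Lambda_{w_1\sigma}+w_1\lambda)$, and hence
\[
\Theta_Q\psi(\sigma,\lambda)=\sum_{w\in W_LW^{\aL}}c_Q(w\Lambda)\,A_{w_1}(\sigma,\lambda)\,\psi(w_1\sigma,w_1\lambda).
\]
This shows that $\Theta_Q$ is well defined, and it gives the estimate. If $\psi$ is of class $PW_r$, then so is a non-zero polynomial multiple of the entire function $\Theta_Q\psi$, and therefore $\Theta_Q\psi$ itself. The commutation is clear from the definition.
\end{proof}

\begin{lem}\label{lem:homology}
Let $P_2\to P_1\to P_0$ be an exact sequence of direct summands of $P_\tau$. Then the homology of $r_QP_2\to r_QP_1\to r_QP_0$ is annihilated by a root polynomial.
\end{lem}

\begin{proof}
The different of the free extension $Z_G\subset Z_L$ of polynomial rings is generated by the Jacobian $\Pi=\prod_{\beta\in\Delta_Q}\langle\cdot,\beta\rangle$. So there are $a_j,a_j^*\in Z_L$ with $\sum_ja_j\tr(a_j^*a)=\Pi a$ for all $a\in Z_L$. Let $\psi\in(i_Qr_QP_1)_\delta$ be a cycle. By Lem.~\ref{lem:denom}, the elements $\Theta_Q(a_j^*q^Q_{|\delta|}\psi)$ are defined. They are cycles in $P_1$, hence boundaries. So
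\[
\Pi\,c_Q\,q_{|\delta|}^Q\,\psi=\sum_ja_j\Theta_Q(a_j^*q^Q_{|\delta|}\psi)
\]
is a boundary, and $c_Q$ acts on $\II$ as a root polynomial. Since $i_Q$ is exact, a root polynomial annihilates those $K_L$-isotypic components of the homology whose type occurs in $\delta$. Finitely many such components generate the homology.
\end{proof}

\subsection{An entire partition of unity with estimates}

Let $n\ge2$, $1\le s\le n$ and $T=\log(2n/s)$. Note that $e^{T}\le n^2$. We first compensate the growth of $q_n$ along the imaginary axis, by a multiplier of Beurling--Malliavin type \cite{BM}.

\begin{lem}\label{lem:mult}
There are entire functions $g_+,g_-$ on $\C$, divisible by $q_n$, such that
\[
(n+|t|)^{-C}e^{-CT|\re t|-Cs\one_{|t|\le2s}}\min(1,\dist(t,\Sigma))^C\le\max_\pm|g_\pm(t)|\le(n+|t|)^Ce^{CT|\re t|}.
\]
\end{lem}

\begin{proof}
Write $t=x+\ii y$, and let $t_j$ be the zeros of $q_n$. By Lem.~\ref{lem:denom}(a),
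\begin{equation}\label{eq:sum}
\sum_j(s+|x-t_j|)^{-1}\le CT\qquad\text{for all }x\in\R .
\end{equation}
Fix a smooth, even, positive function $\vartheta$ with $\vartheta(y)=y^2$ for $|y|\ge1$ and $y^2\le\vartheta(y)\le1$ for $|y|\le1$. Put
\[
v_j(y)=\tfrac12\log\big(t_j^2+s^2\vartheta(y/s)\big),\qquad v=\sum_jv_j,\qquad A_j=s+|t_j| .
\]

We compare $v$ with $\log|q_n|$. Since $|t-t_j|\le e^{v_j(y)}(1+C|x|/A_j)$, we have $\log|q_n(t)|\le v(y)+CT|x|$. If $|y|\ge s$, then $v(y)=\log|q_n(\ii y)|$ and $|\partial_x\log|q_n||\le CT$ by \eqref{eq:sum}. If $|y|<s$, then $v(y)\le v(s)$ and
\[
\log\Big|\frac{q_n(x+\ii s)}{q_n(t)}\Big|\le\tfrac12\sum_j\log\Big(1+\frac{s^2}{|t-t_j|^2}\Big)\le Cs+C\log^+\frac1{\dist(t,\Sigma)} .
\]
For $|x|\ge s$ the term $Cs$ is absorbed by $CT|x|$. Altogether,
\begin{equation}\label{eq:qv}
-CT|x|-Cs\one_{|t|\le2s}-C\log^+\frac1{\dist(t,\Sigma)}\le\log|q_n(t)|-v(y)\le CT|x| .
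\end{equation}

Next, $|v_j'|\le C/(A_j+|y|)$ and $|v_j''|\le C/A_j^2$. So the Poisson integral of $v_j'$ is bounded by $C/A_j$. The same holds for the conjugate Poisson integral, as one sees by splitting it at distance $A_j$ from $y$. By \eqref{eq:sum}, the Poisson extension $v^*$ of $v$ to $x\ge0$ satisfies $|\nabla v^*|\le T_0$, where $T_0=CT$. Hence
\[
U(t)=2T_0|x|-v^*(|x|+\ii y)
\]
is even and subharmonic, and $|U(t)+v(y)|\le3T_0|x|$. Its Riesz measure lies on the imaginary axis and has density between $T_0/\pi$ and $3T_0/\pi$. Let $\mathcal N(\eta)$ be the mass of $\ii[0,\eta]$. Then
\[
U(t)=U(0)+\int_0^\infty\log|1+t^2/\eta^2|\,d\mathcal N(\eta),
\]
because the difference of the two sides is harmonic, even and bounded below by a multiple of $-(1+|t|)$.

Define $\eta_j$ by $\mathcal N(\eta_j)=j$, and put $g(t)=e^{U(0)}\prod_{j\ge1}(1+t^2/\eta_j^2)$. For $|x|\ge1$, integration by parts gives
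\[
\log|g(t)|-U(t)=\int_0^\infty\{\mathcal N(\eta)\}\,\re\Big(\frac1{\eta+\ii t}+\frac1{\eta-\ii t}-\frac2\eta\Big)d\eta .
\]
The fractional part $\{\mathcal N(\eta)\}$ is at most $\min(1,T_0\eta)$. Also $|\eta\pm\ii t|\ge\max(1,|\eta\mp y|)$, and the bracket is $O(|t|^2/\eta^3)$ for $\eta\ge2|t|$. Hence the integral is $O(\log(n+|t|))$. The resulting upper bound for $|g|$ extends to $|x|\le1$, since $|g|$ increases with $|x|$. At least one of the points $t\pm1$ has real part of modulus $\ge1$. By \eqref{eq:qv}, the functions $g_\pm(t)=q_n(t)g(t\pm1)$ have the required properties.
\end{proof}

From now on $Q$ runs through the maximal standard parabolic subgroups, and $q$ is as in Prop.~\ref{prop:key}.

\begin{lem}\label{lem:unity}
There is an ideal $\fI\subset Z'$ of finite codimension, independent of $n$ and $s$, with the following property. For $z\in\fI$ there are functions $\zeta_Q\in q_n^Q\OO_L$ such that
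\[
\sum_Q\tr(c_Q\,q^Q\zeta_Q)=z\ \text{ on }\YY,\qquad
|\zeta_Q(\Lambda)|\le(n+|\Lambda'|)^C\,e^{CT|\re\Lambda'|+Cs\one_{|\Lambda'|\le Cs}} .
\]
\end{lem}

\begin{proof}
All functions will depend on $\Lambda'$ only, so we assume $\aL_G=0$. Let $\Gamma$ be the tuple consisting of the functions
\[
\big(c_Q\,q^Q(g_++\theta g_-)^Q\big)\circ w,\qquad w\in W_G,\quad\theta=0,1,\dots,|\Delta_Q|,
\]
and of fixed polynomials $y_j$ which vanish on $W_G\YY$ and satisfy $\max_j|y_j|\ge\dist(\cdot,W_G\YY)^C$. Products of affine forms will do. Clearly $|\Gamma(\Lambda)|\le(n+|\Lambda|)^Ce^{CT|\re\Lambda|}$. At a given point, each $\beta$ causes cancellation in $g_++\theta g_-$ for at most one $\theta$. Hence
\[
\max_\theta|(g_++\theta g_-)^Q|\ge C^{-1}(\max_\pm|g_\pm|)^Q .
\]

We claim that there is $R$, independent of $n$ and $s$, such that
\begin{equation}\label{eq:lower}
|\Gamma(\Lambda)|\ge(n+|\Lambda|)^{-C}e^{-CT|\re\Lambda|-Cs\one_{|\Lambda|\le Cs}}\qquad\text{for }|\Lambda|\ge R .
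\end{equation}
Fix $m_0>\max_Q\deg(c_Qq^Q)$. If $\dist(\Lambda,W_G\YY)\ge|\Lambda|^{-m_0}$, the $y_j$ give \eqref{eq:lower}. Otherwise, after applying an element of $W_G$, the point $\Lambda$ lies within $|\Lambda|^{-m_0}$ of some $\Lambda_0\in\YY$. Let $\lambda_*$ be the longer of the real and imaginary parts of $\Lambda_0|_{\aL}$. Using $W^{\aL}$, we may assume that $\lambda_*$ is dominant. Let $Q$ correspond to a simple restricted root which is largest on $\lambda_*$. Then, for \emph{all} $\beta\in\Delta_Q$, the real or the imaginary part of $\langle\Lambda,\beta\rangle$ is at least $|\Lambda|/C$. For large $R$, these numbers have distance at least $2$ from $\Sigma$ and from any fixed bounded set. Since $c_Q$ is a root polynomial on $\YY$, we get $|c_Qq^Q|\ge1$ at $\Lambda_0$, hence $\ge\frac12$ at $\Lambda$. Now Lem.~\ref{lem:mult} gives \eqref{eq:lower}.

Choose a fixed monic polynomial $q_*$ with zeros in $\Sigma$ which vanishes to sufficiently high order at all points of $\Sigma$ in a sufficiently large interval. Let $\Gamma_0$ arise from $\Gamma$ when $g_++\theta g_-$ is replaced by $q_*$. By Lem.~\ref{lem:mult},
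\begin{equation}\label{eq:lower2}
|\Gamma(\Lambda)|\ge n^{-C}e^{-Cs}|\Gamma_0(\Lambda)|\qquad\text{for }|\Lambda|\le R .
\end{equation}
The argument for \eqref{eq:lower} shows that the polynomials $\Gamma_0$ have a bounded, hence finite, set of common zeros. Put $m=2\dim\hL+1$ and $\fI=Z'\cap(\Gamma_0)^m$. This ideal has finite codimension, and each $z\in\fI$ is $O(|\Gamma_0|^m)$ on $|\Lambda|\le R$.

We apply Skoda's division theorem \cite[Thm.~1]{Sk}. If $\omega$ is plurisubharmonic and the right hand side below is finite, then $z=\sum_j\Gamma_j\xi_j$ with entire functions $\xi_j$ satisfying
\[
\int|\xi|^2|\Gamma|^{-2m+2}e^{-\omega}\le2\int|z|^2|\Gamma|^{-2m}e^{-\omega}.
\]
For $s_1>0$, the function $\omega_0(\Lambda)=|\re\sqrt{\langle\Lambda,\Lambda\rangle+4s_1^2}\,|$ is plurisubharmonic, and
\[
s_1\one_{|\Lambda|\le s_1}\le\omega_0(\Lambda)\le3|\re\Lambda|+2s_1\one_{|\Lambda|\le5s_1}.
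\]
To check the upper bound, note that always $\omega_0\le|\re\Lambda|+2s_1$. If $|\re\Lambda|\le s_1$ and $|\im\Lambda|\ge4s_1$, the square root has imaginary part of modulus at least $|\im\Lambda|/2$, and so $\omega_0\le2|\re\Lambda|$.

Take $s_1=C_1s$ and $\omega=C_1(\log(n^2+|\Lambda|^2)+T|\re\Lambda|+\omega_0)$, with $C_1$ large. By \eqref{eq:lower} and \eqref{eq:lower2}, the right hand integral is bounded independently of $n$ and $s$. The mean value inequality on unit balls shows that the $\xi_j$ obey a bound of the form claimed for $\zeta_Q$. Finally, average the identity $z=\sum_j\Gamma_j\xi_j$ over $W_G$. On $\YY$ it becomes
\[
z=\sum_{Q,\theta}\tr\big(c_Q\,q^Q(g_++\theta g_-)^Q\,\xi_{Q,\theta}\big),
\]
and each $\xi_{Q,\theta}$ may be replaced by its average over $W_L$. Put $\zeta_Q=\sum_\theta(g_++\theta g_-)^Q\xi_{Q,\theta}$.
\end{proof}

\subsection{Construction of the boundary data}

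\begin{proof}[Proof of Prop.~\ref{prop:key}]
Take $\fI$ from Lem.~\ref{lem:unity}. Fix $\delta$ and put $n=|\delta|$; the parameter $s=s(\delta)$ will be chosen below. At the points $\Lambda_\sigma+\lambda$ with $\lambda\in\ii\aL^*$ we have $|\zeta_Q|\le(n+|\lambda|)^C\exp(m\one_{|\lambda'|\le m})$, with a positive integer $m\le Cs$.

We first split off the exponential factor by writing $1=a_0h_0+a_1h_1$ in $\OO_G$. If $\CC=\cS'$, we take $s=1$, $a_1=0$ and $a_0=h_0=h_1=1$. If $\CC=C^\infty$, we use a cut-off function of Ehrenpreis type,
\[
\chi(t)=c_m\int_{-4m}^{4m}\Big(\frac{\sin((t-y)/m)}{(t-y)/m}\Big)^{2m}dy,
\]
where $c_m\le C$ normalizes the integral over $\R$ to be $1$. This function is even and entire, and $|\chi(t)|\le Cme^{2|\im t|}$. In a fixed horizontal strip we have $|1-\chi|\le Ce^{-2m}$ for $|\re t|\le m$, and $|\chi|\le Ce^{-2m}$ for $|\re t|\ge7m$. Substitute $t=\sqrt{-\Omega'}$ and put
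\[
a_0=1-\chi,\quad h_0=1,\qquad a_1=e^{-m},\quad h_1=e^m\chi .
\]
Note that $|\im t|\le|\re\Lambda|$, and that $t^2=|\lambda'|^2-|\Lambda_\sigma|^2$ for imaginary $\lambda$. So, for both classes,
\begin{equation}\label{eq:ah}
|a_\iota\zeta_Q|\le(n+|\lambda|)^C,\qquad|h_\iota|\le n^Ce^{Cs\one_{|\lambda'|\le Cs}}\qquad\text{on }\Lambda_\sigma+\ii\aL^* .
\end{equation}
The operator $-\Omega'$ is of Laplace type on ${}^0G/K$. By the spectral theorem and finite propagation speed, $h_\iota$ defines a $G$-equivariant operator $C_r^\infty(X,\E_\tau)\to C^\infty_{r+2}(X,\E_\tau)$ of $L^2$-norm at most $n^Ce^{Cs}$. On Fourier transforms it acts by multiplication.

By Lem.~\ref{lem:PW}(a), Lem.~\ref{lem:denom} and Lem.~\ref{lem:trace}, the formula
\[
\widehat{B_{Q,\iota}\Phi}=\Theta_Q(a_\iota\zeta_Q\hat\Phi)
\]
defines operators $B_{Q,\iota}:\mathcal C^Q_{r,\delta}\to C^\infty_{r+CT}(X,\E_\tau)_\delta$. They commute with $\End(P_\tau)$. If $f$ has type $\delta$, then $\hat f\in\OO_GP_{\tau,\delta}$, so Lem.~\ref{lem:unity} gives the inversion formula
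\begin{equation}\label{eq:inv}
zf=\sum_{Q,\iota}B_{Q,\iota}\,q^QR_Q\,h_\iota f .
\end{equation}
For $i\in\delta$ and $f\in C_r^\infty(X_L,\E_\tau)$, put $B_{Q,\iota,i}f=B_{Q,\iota}\Phi$, where
\[
\Phi(k)=\int_{K_L}\overline{\phi_i(kk_1)}\;k_1\cdot f\,dk_1 .
\]
Then $\|\hat\Phi(\lambda)\|\le\|\hat f(\lambda)\|$. We combine Lem.~\ref{lem:PW}(b) for $L$, \eqref{eq:ah}, Lem.~\ref{lem:trace} and Lem.~\ref{lem:PW}(c). Since the operators commute with $\Omega$, we obtain
\begin{equation}\label{eq:B}
\|B_{Q,\iota,i}f\|_j\le C_j\,n^Ce^{Cr}\|f\|_{j+C}.
\end{equation}
Let $b_{Q,\iota,i}$ and $h_{\iota,i}$ be the transposes of $B_{Q,\iota,i}$ and $h_\iota$. Then (i) holds. For $f$ of type $\delta$ we have $R_Qf=\sum_{i\in\delta}\bar\phi_i\otimes\int_K\phi_i\,R_Qf\,dk$. So the transpose of \eqref{eq:inv} is the $\tilde\delta$-component of the identity in (iii). Only the estimates remain.

If $\CC=\cS'$, then $e^T=2n$, and \eqref{eq:B} gives $\|b_{Q,\iota,i}u\|_{(j+C)}\le n^{C_j}\|u\|_{(j)}$. So the families are tame.

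Let $\CC=C^\infty$. By interior elliptic regularity, for any fixed $j_0$, the topology of $C^\infty$ is defined by the semi-norms
\[
v\mapsto\sup\{|\langle\Omega^jv,f\rangle| : f\in C^\infty_r,\ \|f\|_{j_0}\le1\},\qquad j,r\ge0,
\]
and their finiteness characterizes smoothness. The Fourier components of $u$ decrease rapidly. So there are integers $j(\delta)\to\infty$ such that, for almost all $\delta$, the $C^{j(\delta)}$-norm of $u_{\tilde\delta}$ on $B_{j(\delta)}$ is at most $|\delta|^{-j(\delta)}$. We choose $s(\delta)$ so that
\[
T\to\infty\qquad\text{and}\qquad T=o(j(\delta)).
\]
The first condition means $s=o(n)$. For $f\in C_r^\infty(X_L,\E_\tau)$, \eqref{eq:B} gives
\[
|\langle\Omega^jb_{Q,\iota,i}u,f\rangle|\le n^Ce^{Cr}\,\|\Omega^ju_{\tilde\delta}\|_{L^2(B_{r+CT})}\,\|f\|_C .
\]
By the second condition this is rapidly decreasing, so the families are tame.

The second bound in (ii) follows from $\|h_\iota\|\le n^Ce^{Cs}$ and $s=o(n)$. For the first, let $f\in C_r^\infty(X,\E_\tau)_\delta$. The factor $e^{Cs}$ in \eqref{eq:ah} occurs only where $|\lambda'|\le Cs$. There, Lem.~\ref{lem:PW}(b) provides the factor $e^{Cs/c_r-c_rn}$, and the product of the two is bounded because $s=o(n)$. Now Lem.~\ref{lem:PW}(c) gives $\|h_\iota f\|_0\le C_rn^C\|f\|_C$. The first bound in (ii) follows by transposition.
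\end{proof}

\section{On the induction over the rank}\label{sect:ind}

Let $l\ge1$, and assume \textbf{(A)} and \textbf{(B)} for all groups with smaller $l$. In particular they hold for all proper Levi subgroups of $G$ and of ${}^0G$.

\subsection{Solutions coming from Levi subgroups}

\begin{lem}\label{lem:step}
Let $P_2\to P_1\to P_0$ be a complex of direct summands of $P_\tau$, and let $\fI=\fI(\tau,q)$.
\begin{itemize}
\item[(a)] If $q^Q$ annihilates the homology of $r_QP_\bullet$ for all maximal $Q$, then $\fI$ annihilates the cohomology of $\Sol(P_0)\to\Sol(P_1)\to\Sol(P_2)$.
\item[(b)] If $V$ is the cokernel of $P_1\to P_0$, then $\fI\Sol(V)\subset\Sol^d(V)$ for some $d$.
\end{itemize}
\end{lem}

\begin{proof}
Let $z\in\fI$. We apply Prop.~\ref{prop:key} and suppress the indices $Q$ and $\iota$.

(a) Let $u\in\Sol(P_1)$ vanish on the image of $P_2$. By (i), $b_iu$ vanishes on the image of $r_QP_2$. So $q^Qb_iu$ vanishes on the kernel of $r_QP_1\to r_QP_0$, and defines a solution of the image of this map. By \textbf{(A)} for $L$, this tame family lifts to a tame family $v_i\in\Sol(r_QP_0)$. Then $\sum h_i(\phi_i*v_i^\sharp)\in\Sol(P_0)$ maps to $zu$.

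(b) Let $u\in\Sol(V)$. By (i), $(q^Qb_iu)$ is a tame family in $\Sol(r_QV)$. By \textbf{(B)} for $L$, it lifts to a tame family of $d$-expansions $\sum_\nu\varphi_{i\nu}*e_{i\nu}$, where $d$ depends only on $V$. Therefore
\[
zu=\sum_{i,\nu}h_i\big(\phi_i*(\varphi_{i\nu}*e_{i\nu})^\sharp\big)=\sum_{i,\nu}(\phi_i*\varphi_{i\nu})*h_ie_{i\nu}^\sharp .
\]
The function $\phi_i*\varphi_{i\nu}$ on $K$ has norm at most $1$ and the same type as $\phi_i$. It vanishes unless the $K_L$-type $\delta_{i\nu}$ of $\varphi_{i\nu}$ satisfies $|\delta_{i\nu}|\le C|i|$, and we omit the vanishing terms. By (i), $h_ie_{i\nu}^\sharp$ lies in $\Sol(V)$ and is annihilated by $\nL^d$; for $\CC=C^\infty$ it is exponential of order $\le d$.

For $\cS'$ the required summability is now immediate. For $C^\infty$, the two bounds in (ii) dominate the two parts of \eqref{eq:abs} by
\[
\sum_{i,\nu}|i|^Cp'\big((\varphi_{i\nu}*e_{i\nu})^\sharp\big)\qquad\text{and}\qquad C_\epsilon\sum_{i,\nu}e^{-\epsilon|\delta_{i\nu}|/C}p'(e^\sharp_{i\nu}).
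\]
Both sums are finite by tameness.
\end{proof}

\subsection{The remaining finitely many infinitesimal characters}

\begin{lem}\label{lem:HC}
If $G={}^0G$, then \textbf{(A)} and \textbf{(B)} hold for all Harish-Chandra modules.
\end{lem}

\begin{proof}
Choose a $K$-invariant, $G$-continuous Hilbert norm on $V$. Let $V^\CC$ be the space of functionals whose norm on $V_\delta$ is at most $e^{o(|\delta|)}$ if $\CC=C^\infty$, and polynomially bounded if $\CC=\cS'$. By the Casselman--Wallach theorem, $V\mapsto V^\CC$ is an exact functor. Solutions are real analytic, so evaluation at $1\in G$ embeds $\Sol(V)$ into $V^*$. Taking matrix coefficients shows that $V^\CC\subset\Sol(V)$. For $C^\infty$ this uses that the $K$-components of $gv$, $v\in V$, decrease exponentially, locally uniformly in $g$.

The solutions annihilated by $\nL^d$ form the finite-dimensional space $(V/\nL^dV)^*$. These functionals are polynomially bounded, since they factor through the natural map
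\[
V\to\Ind_{MAN}^G(V/\nL^dV)\subset L^2(K)\otimes V/\nL^dV .
\]
Hence $\Sol^d(V)\subset V^\CC$. For large $d$ this map is injective, by Casselman's theorem \cite[Sect.~4.2]{Wa}. Extending $\xi\in V^\CC$ by zero on the orthogonal complement, we obtain
\begin{equation}\label{eq:HCexp}
\xi=\sum_{i,j}\xi_{ij}\,\phi_i*e_j .
\end{equation}
Here $(e_j)$ is a basis of $(V/\nL^dV)^*$ consisting of exponential solutions. The scalars $\xi_{ij}$ depend linearly on $\xi$ and have the same growth as $\xi$. Since $\phi_i*e_j$ decreases exponentially in each semi-norm of $C^\infty$, this is a $d$-expansion, after increasing $d$. Thus \textbf{(B)} is equivalent to $\Sol(V)=V^\CC$. In this form \textbf{(B)} clearly passes to quotients and extensions. Both \textbf{(A)} and \textbf{(B)} pass to tensor products with finite-dimensional $G$-modules $F$, because $\Sol(F\otimes V)\cong F^*\otimes\Sol(V)$ naturally in $V$.

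We claim that each irreducible $\pi$ is a quotient of a Harish-Chandra module satisfying \textbf{(A)} and \textbf{(B)}. As in \cite{BK,GKKS}, we shift far into the positive chamber. Let $\pi$ be a quotient of $I(\sigma,\lambda)$, and choose $\tau$ containing $\sigma$. Take $F$ and $\varpi$ from the proof of Lem.~\ref{lem:denom}, for the minimal parabolic subgroup. Then $\pi$ is a quotient of $F^{\otimes m}\otimes I(\sigma,\lambda+m\varpi)$ for every $m$. For large $m$, none of the polynomials $q_n^Q$ vanishes at $\Lambda_m=\Lambda_\sigma+\lambda+m\varpi$. By Lem.~\ref{lem:denom}, $I(\sigma,\lambda+m\varpi)$ is then a quotient of $P_\tau$.

Choose $z_1=\Omega,z_2,\dots,z_l\in Z_G$ whose symbols restrict to a homogeneous system of parameters of $S(\aL)$. For every standard Levi subgroup $L$, including $G$, their common zero set in $\pL_{L,\C}^*$ is the nilpotent cone. It has codimension $l$ by \cite{KR}, so the symbols form a regular sequence in $S(\pL_L)$. Hence the Koszul complex of the elements $z_j-z_j(\Lambda_m)$ on $P_\tau$ resolves a Harish-Chandra module $V_m$, and it remains a resolution after applying any $r_Q$.

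The terms of this complex do not depend on $m$. So Lem.~\ref{lem:step}, with $q=1$, gives a single ideal $\fI$ of finite codimension which, for every $m$, annihilates $\Ext^p(V_m)$ for $p\ge1$ and maps $\Sol(V_m)$ into some $\Sol^d(V_m)$. This ideal contains a non-zero polynomial in $\Omega$, which acts on $V_m$ by a non-zero scalar for large $m$. Then $V_m$ satisfies \textbf{(A)} and \textbf{(B)}, and $F^{\otimes m}\otimes V_m$ maps onto $\pi$. This proves the claim.

Consequently all Harish-Chandra modules satisfy \textbf{(B)}, and $\Sol$ is exact on them. Let $V_1$ be the kernel of the surjection in the claim. The long exact sequence gives $\Ext^1(\pi)=0$ and $\Ext^{p+1}(\pi)\cong\Ext^p(V_1)$ for $p\ge1$. So \textbf{(A)} follows by induction on $p$ and on the length.
\end{proof}

\begin{lem}\label{lem:finite}
\textbf{(A)} and \textbf{(B)} hold if $V$ is annihilated by an ideal $\mathfrak J\subset Z'$ of finite codimension.
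\end{lem}

\begin{proof}
First let $V=V_0\otimes U$, where $V_0$ is a Harish-Chandra module for ${}^0G$ and $U$ is a finitely generated $S(\aL_G)$-module. We apply the K\"unneth formula for nuclear Fr\'echet spaces, or their duals, to a tensor product of resolutions. By Lem.~\ref{lem:HC} and Thm.~\ref{thm:EP}, it gives \textbf{(A)} and $\Sol(V)=V_0^\CC\widehat\otimes\Sol(U)$. So every solution has the form \eqref{eq:HCexp}, with coefficients $\xi_{ij}\in\Sol(U)$ of growth $e^{o(|i|)}$, respectively of polynomial growth. Lifting them to $d$-expansions of the same growth proves \textbf{(B)}.

In general, choose $\tau$ containing a $K$-type of each of the finitely many irreducible $({}^0\g,K)$-modules annihilated by $\mathfrak J$. Let $V_0$ consist of the $K$-finite vectors in $\Hom_{\U(\kk)}(\U({}^0\g),E_\tau)$ annihilated by $\mathfrak J$. This is a Harish-Chandra module. The space $U=\Hom_K(E_\tau,V)$ is finitely generated over $S(\aL_G)$. There is a $K$-equivariant, $S(\aL_G)$-linear map $V\to E_\tau\otimes U$ which is injective on the isotypic components belonging to $\tau$. Since $V$ is a union of Harish-Chandra modules for ${}^0G$, Frobenius reciprocity turns it into a homomorphism $V\to V_0\otimes U$. The kernel contains no $K$-type of $\tau$, so it is zero.

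The cokernel $V_1$ is again annihilated by $\mathfrak J$, and $\Ext^p(V)\cong\Ext^{p+1}(V_1)$ for $p\ge1$. So \textbf{(A)} follows by descending induction on $p$. Then $\Sol(V_0\otimes U)\to\Sol(V)$ is onto, which gives \textbf{(B)}.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Thm.~\ref{thm:FP} and Thm.~\ref{thm:ext}]
Let $V$ be finitely generated. Apply Lem.~\ref{lem:homology} and Lem.~\ref{lem:step} to a resolution of $V$. We get an ideal $\fI=(z_1,\dots,z_t)\subset Z'$ of finite codimension and an integer $d$ such that
\[
\fI\Ext^p(V)=0\quad(p\ge1),\qquad\fI\Sol(V)\subset\Sol^d(V).
\]
By the Artin--Rees lemma, for large $m$, no non-zero element of $\fI^mV$ is annihilated by $\fI$. So the map
\[
V\to V^t\oplus V/\fI^mV,\qquad v\mapsto(z_1v,\dots,z_tv,v+\fI^mV),
\]
is injective. If $\Ext^{p+1}$ vanishes on all finitely generated modules, this map induces a surjection
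\[
\Ext^p(V)^t\oplus\Ext^p(V/\fI^mV)\to\Ext^p(V).
\]
For $p\ge1$ the first summand maps to zero, and the second vanishes by Lem.~\ref{lem:finite}. So \textbf{(A)} follows by descending induction on $p$. For $p=0$ we get $\Sol(V)=\fI\Sol(V)+\Sol(V/\fI^mV)$, and Lem.~\ref{lem:finite} gives \textbf{(B)}. This completes the induction, and proves Thm.~\ref{thm:ext} and Thm.~\ref{thm:FP}(b).

Take $d$ large enough for both classes. The module $U=V/\nL^dV$ is finitely generated over $S(\aL)$, so it defines a system with constant coefficients on $\aL$. Write $\bar v$ for the class of $v$ in $U$. The formula
\begin{equation}\label{eq:waves}
u(v)(ank)=\eta(n\cdot\overline{kv})(a)
\end{equation}
identifies the solutions $\eta$ of this system topologically with the solutions $u\in\Sol(V)$ annihilated by $\nL^d$. Thus the families which Thm.~\ref{thm:EP} attaches to $U$ give algebraic families $e_j(\lambda)$, $\lambda\in Y_j$, for $V$.

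Given a $d$-expansion of $u$, put $u_i=\sum_\nu(\varphi_\nu,\phi_i)_{L^2}\,e_\nu$. Then $\nL^du_i=0$ and $u_{\tilde\delta}=\sum_{i\in\delta}\phi_i*u_i$. The family $(u_i)$ has growth $e^{o(|i|)}$ for $C^\infty$, and it is tame for $\cS'$. By Thm.~\ref{thm:EP} it lifts to measures $\mu_{ji}$ on $Y_j$ with the same growth. For $C^\infty$ this is (a). For $\cS'$, let $c_i\asymp|i|^2$ be the eigenvalue of $\Delta_K$ on $\phi_i$, and put $\mu_j=\sum_ic_i^{-m}\mu_{ji}\otimes\phi_i\,dk$ with $m$ large. This gives the representation in (c). Conversely, the integrals in (c) converge in $\cS'$ and are solutions.
\end{proof}

\section{Going beyond admissible modules}\label{sect:beyond}

For a finitely generated $(\g,K)$-module $V$, with presentation $P_\gamma\to P_\tau\to V\to0$, put
\[
V^\infty=\operatorname{coker}\big(\cS(X,\E_\gamma)\to\cS(X,\E_\tau)\big).
\]
This is a right exact functor with values in representations of $G$. In the case of Harish-Chandra modules, parts (a) and (b) of the next theorem are due to Casselman and Wallach. Part (c) is then Casselman's comparison conjecture, which was recently proved for linear groups by Xiao and Yu \cite{XY}.

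\begin{thm}\label{thm:CW}
Let $V$ be any finitely generated $(\g,K)$-module.
\begin{itemize}
\item[(a)] $V^\infty$ is a nuclear Fr\'echet space, and the functor $V\mapsto V^\infty$ is exact. On Harish-Chandra modules it is the Casselman--Wallach globalization.
\item[(b)] For large $d$, the natural map from $V^\infty$ to the representation smoothly induced from the $MAN$-module $\cS(\aL)\otimes_{S(\aL)}V/\nL^dV$ is a closed embedding.
\item[(c)] For every standard parabolic subgroup $Q$ and every $p$, there is a natural isomorphism $H_p(\nL_Q,V^\infty)\cong H_p(\nL_Q,V)^\infty$ of representations of $L$.
\end{itemize}
\end{thm}

\begin{proof}
Take $\CC=\cS'$, and let $P_\bullet$ be a resolution of $V$ by modules $P_\tau$.

(a) The dual of the Fr\'echet complex $P_\bullet^\infty$ is $\Sol(P_\bullet)$, which is exact in positive degrees by Thm.~\ref{thm:ext}. By the closed range theorem, all differentials of $P_\bullet^\infty$ have closed range, and $P_\bullet^\infty$ is a resolution of $V^\infty$. So $V^\infty$ is Hausdorff and the derived functors vanish. For a Harish-Chandra module, the natural map from $V^\infty$ to the Casselman--Wallach globalization has the transpose $V^\CC\to\Sol(V)$. This is bijective by the proof of Lem.~\ref{lem:HC}.

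(b) By \eqref{eq:waves}, the transpose of the map sends a distribution on $K$, with values in the solutions annihilated by $\nL^d$, to its Poisson integral. By Thm.~\ref{thm:FP}(c) the transpose is onto. A map of Fr\'echet spaces with surjective transpose is a closed embedding.

(c) Each $P_\tau$ is free over $\U(\nL_Q)$, so $P_\bullet/\nL_QP_\bullet$ computes $H_*(\nL_Q,V)$. We have $\cS(X,\E_\tau)\cong\cS(N_Q)\widehat\otimes\cS(X_L,\E_\tau)$, where $\cS(N_Q)$ is the usual Schwartz space of $N_Q\cong\nL_Q$. By the Poincar\'e lemma for Schwartz forms, the $\nL_Q$-homology of $P_\tau^\infty$ is concentrated in degree $0$, where it equals $(P_\tau/\nL_QP_\tau)^\infty$. Since $P_\bullet^\infty$ resolves $V^\infty$, the complex $(P_\bullet/\nL_QP_\bullet)^\infty$ computes $H_*(\nL_Q,V^\infty)$. Now apply (a) to $L$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ar} J.~Arthur, A Paley--Wiener theorem for real reductive groups, \emph{Acta Math.} 150 (1983).
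\bibitem{BS} E.~P.~van den Ban, S.~Souaifi, A comparison of Paley--Wiener theorems for real reductive Lie groups, \emph{J. reine angew. Math.} 695 (2014); arXiv:1111.3973.
\bibitem{BK} J.~Bernstein, B.~Kr\"otz, Smooth Fr\'echet globalizations of Harish-Chandra modules, \emph{Israel J. Math.} 199 (2014).
\bibitem{BM} A.~Beurling, P.~Malliavin, On Fourier transforms of measures with compact support, \emph{Acta Math.} 107 (1962).
\bibitem{Ca} W.~Casselman, Canonical extensions of Harish-Chandra modules to representations of $G$, \emph{Canad. J. Math.} 41 (1989).
\bibitem{De} P.~Delorme, Sur le th\'eor\`eme de Paley--Wiener d'Arthur, \emph{Ann. of Math.} 162 (2005).
\bibitem{Eh} L.~Ehrenpreis, \emph{Fourier Analysis in Several Complex Variables}, Wiley, 1970.
\bibitem{GKKS} H.~Gimperlein, B.~Kr\"otz, J.~J.~Kuit, H.~Schlichtkrull, A Paley--Wiener theorem for Harish-Chandra modules, arXiv:2010.04464.
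\bibitem{HC} Harish-Chandra, Harmonic analysis on real reductive groups III, \emph{Ann. of Math.} 104 (1976).
\bibitem{Ho} L.~H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.
\bibitem{Ka} M.~Kashiwara, Equivariant derived category and representation of real semisimple Lie groups, in: Lecture Notes in Math. 1931, Springer, 2008.
\bibitem{K6} M.~Kashiwara, A.~Kowata, K.~Minemura, K.~Okamoto, T.~Oshima, M.~Tanaka, Eigenfunctions of invariant differential operators on a symmetric space, \emph{Ann. of Math.} 107 (1978).
\bibitem{KS} M.~Kashiwara, W.~Schmid, Quasi-equivariant $\mathcal D$-modules, equivariant derived category, and representations of reductive Lie groups, in: \emph{Lie Theory and Geometry}, Birkh\"auser, 1994.
\bibitem{KnSt} A.~W.~Knapp, E.~M.~Stein, Intertwining operators for semisimple groups II, \emph{Invent. Math.} 60 (1980).
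\bibitem{Ko} B.~Kostant, On the tensor product of a finite and an infinite dimensional representation, \emph{J. Funct. Anal.} 20 (1975).
\bibitem{KR} B.~Kostant, S.~Rallis, Orbits and representations associated with symmetric spaces, \emph{Amer. J. Math.} 93 (1971).
\bibitem{OP} M.~Olbrich, G.~Palmirotta, Solvability of invariant systems of differential equations on $\mathbb H^2$ and beyond, arXiv:2206.01835.
\bibitem{OP2} M.~Olbrich, G.~Palmirotta, A topological Paley--Wiener--Schwartz theorem for sections of homogeneous vector bundles on $G/K$, arXiv:2202.06905.
\bibitem{OSW} T.~Oshima, Y.~Saburi, M.~Wakayama, A note on Ehrenpreis' fundamental principle on a symmetric space, in: \emph{Algebraic Analysis} II, Academic Press, 1988; Paley--Wiener theorems on a symmetric space and their application, \emph{Differential Geom. Appl.} 1 (1991).
\bibitem{OS} T.~Oshima, J.~Sekiguchi, Eigenspaces of invariant differential operators on an affine symmetric space, \emph{Invent. Math.} 57 (1980).
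\bibitem{Pa} V.~P.~Palamodov, \emph{Linear Differential Operators with Constant Coefficients}, Springer, 1970.
\bibitem{dR} J.~W.~de Roever, \emph{Complex Fourier Transformation and Analytic Functionals with Unbounded Carriers}, Mathematical Centre Tracts 89, Amsterdam, 1978.
\bibitem{Sk} H.~Skoda, Application des techniques $L^2$ \`a la th\'eorie des id\'eaux d'une alg\`ebre de fonctions holomorphes avec poids, \emph{Ann. Sci. \'Ecole Norm. Sup.} 5 (1972).
\bibitem{SV} B.~Speh, D.~A.~Vogan, Reducibility of generalized principal series representations, \emph{Acta Math.} 145 (1980).
\bibitem{VW} D.~A.~Vogan, N.~R.~Wallach, Intertwining operators for real reductive groups, \emph{Adv. Math.} 82 (1990).
\bibitem{Wa} N.~R.~Wallach, \emph{Real Reductive Groups} I, II, Academic Press, 1988, 1992.
\bibitem{XY} J.~Xiao, J.~Yu, A proof of Casselman's comparison conjecture, arXiv:2611.25367.
\end{thebibliography}

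\end{document}
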